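\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Rochlin's invariant of a homotopy $S^1\times S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Rochlin invariant of every smooth homotopy $S^1\times S^3$ is zero. It follows that the invariant vanishes for every smooth 2-knot with infinite cyclic group, and that every smooth homotopy $S^1\times S^3$ is smoothly $s$-cobordant to the standard one. The proof compares $SU(2)$ and $SU(3)$ instantons on a long piece of the infinite cyclic cover.
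\end{abstract}

\maketitle

\section{Introduction}

A \emph{homotopy $S^1\times S^3$} is a closed, oriented, smooth 4-manifold $X$ homotopy equivalent to $S^1\times S^3$. Surgery on a smooth 2-knot with group $\Z$ produces one. Its \emph{Rochlin invariant} $\mu(X)\in\Z/16$ is that of a 3-manifold generating $H_3(X)$, such as a capped off Seifert hypersurface. A manifold with $\mu(X)\ne0$ would be an exotic $S^1\times S^3$, and it would exist if surgery theory worked smoothly in dimension four. Cappell and Shaneson \cite{CS} realized the relevant surgery obstruction after adding copies of $S^2\times S^2$, and Scharlemann \cite{Sch} needed only one copy. Whether $\mu(X)$ can be nonzero without any stabilization is a long-standing question; see \cite{FO,RS2,MRS}.

We show that it cannot.

\begin{theorem}\label{main}
Every smooth homotopy $S^1\times S^3$ has $\mu(X)=0$. In particular, the Rochlin invariant of a smooth 2-knot with infinite cyclic group is zero.
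\end{theorem}

This was predicted by Furuta and Ohta \cite{FO}. They conjectured that their count of flat connections, which vanishes when $\pi_1=\Z$, reduces mod 2 to $\mu/8$. Ruberman and Saveliev \cite{RS1} verified the conjecture for mapping tori of finite order diffeomorphisms. The Rochlin invariant has also been lifted to a Seiberg--Witten invariant \cite{MRS,LRS}, but that lift has not been shown to vanish when $\pi_1=\Z$. Taubes's work on periodic ends \cite{T87} rules out the Poincar\'e sphere as a generator of $H_3(X)$, and Taniguchi \cite{Tan} rules out larger classes of homology spheres. Theorem \ref{main} requires no information about the 3-manifold.

Since $\mu$ is the only obstruction to a smooth $s$-cobordism, we also obtain a classification.

\begin{theorem}\label{scob}
Every smooth homotopy $S^1\times S^3$ is smoothly $s$-cobordant to $S^1\times S^3$.
\end{theorem}

How can one compute the Rochlin invariant of a hypersurface that one does not know? Our starting point is the idea used by Sunukjian \cite{Su} to obstruct 0-concordance, which goes back to Ruberman \cite{R}: in a cyclic cover, two Seifert hypersurfaces cobound a 4-manifold with trivial intersection form. We make this cobordism very long and cap off its ends (Section 2). We then express $\mu(X)$ as a characteristic number of a family of bundles over the resulting closed manifold (Section 3). A moduli space of $SU(2)$ connections supplies such a family (Sections 4 and 5), and a moduli space of $SU(3)$ connections shows that the number is zero (Section 6).

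Several of the tools are borrowed. The concentrated end of the $SU(2)$ moduli space is used as in Donaldson's theorem \cite{D83}. Gluing and the use of small eigenvalues to absorb obstructions come from Taubes \cite{T82,T84}. Obtaining a relation from the link of the reducibles in a larger moduli space follows Pidstrigach--Tyurin \cite{PT} and Feehan--Leness \cite{FL}, and we describe that link by the blow-up of Kronheimer and Mrowka \cite{KM}.

\section{Basics about Seifert hypersurfaces and cyclic covers}

We write $e$ for the Euler characteristic and $\sigma$ for the signature. We use the theorem of Freedman and Quinn that a closed oriented 4-manifold with $\pi_1=\Z$ and $e=0$ is homeomorphic to $S^1\times S^3$ \cite[Theorem 10.7A]{FQ}.

\subsection{Rochlin's invariant}
Let $X$ be a homotopy $S^1\times S^3$, and fix a generator of $H_3(X)$. A \emph{cross-section} is a connected smooth hypersurface $M$ representing this generator. It lifts to the infinite cyclic cover $\widetilde X$, and inherits a spin structure from the unique one there. Define
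\[
\mu(X)=\sigma(V)\bmod 16,
\]
where $V$ is a smooth spin 4-manifold with spin boundary $M$.

\begin{prop}[\cite{R,Su}]
The number $\mu(X)$ does not depend on $M$, and it is unchanged by passing to a finite cyclic cover.
\end{prop}

\begin{proof}
Two cross-sections have disjoint lifts, which cobound a compact spin submanifold of $\widetilde X$. Its intersection form vanishes because $H_2(\widetilde X)=0$, so its signature is zero. A cross-section of $X$ lifts to a cross-section of any finite cyclic cover.
\end{proof}

If a smooth 2-knot $K$ has group $\Z$, then surgery on $K$ gives a manifold $X$ with $\pi_1=\Z$ and $e=0$. A capped off Seifert hypersurface is a cross-section, so the Rochlin invariant of $K$ is $\mu(X)$.

\subsection{A closed manifold with a long neck}
Let $M_l$, $l\in\Z$, be the lifts of $M$ in order, and let $X[l,l']$ be the region between $M_l$ and $M_{l'}$. The homeomorphism with $S^1\times S^3$ gives locally flat 3-spheres $S_l\subset\widetilde X$, permuted by the covering translations, with topological products between them. After passing to a finite cover, we may assume that $S_l$ lies in the interior of $X[l,l+1]$.

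Take $V$ simply connected, and let $V^*=-V\,\#\,e(V)K3$. For a large integer $L$, put
\[
Z=V\cup X[-L,L]\cup V^*.
\]
We write $Z_{\le l}$ and $Z_{\ge l}$ for the two sides of $M_l$. Let $P_-$ be the part of $Z$ to the left of $S_{-L}$, and $P_+$ the part to the right of $S_{L-1}$. The \emph{caps} and their enlargements are
\[
V_-=Z_{\le-L+1},\quad V_-'=Z_{\le-L+2},\qquad V_+=Z_{\ge L-1},\quad V_+'=Z_{\ge L-2}.
\]
None of these pieces depends on $L$. Put $k_\pm=b^+(P_\pm)$. By adding copies of $S^2\times S^2$ to $V$ beforehand, we arrange that $4\mid k_-$. The following properties hold.

\begin{enumerate}
\item[(Z1)] $Z$ is spin, and it is simply connected by van Kampen's theorem. We have $e(Z)=24e(V)$ and $\sigma(Z)=-16e(V)$. Thus $p_1(\Lambda^+)=2e+3\sigma=0$, and $\Lambda^+$ is trivial.
\item[(Z2)] $H_2(Z)$ is the orthogonal sum of $H_2(P_-)$ and $H_2(P_+)$. Also $\sigma(P_-)=\sigma(V)$, since $P_-\setminus V$ lies in $\widetilde X$.
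\item[(Z3)] Loops in $V_\pm$ contract in the interior of $V'_\pm$, and loops in $X[l,l+1]$ contract in the interior of $X[l-1,l+2]$. In each case there is a simply connected region in between, bounded by some of the spheres $S_l$.
\end{enumerate}

Give $Z$ a metric which is independent of $L$ on the caps and is pulled back from $X$ on the neck. Choose it to be flat near a point $x_0$ in the interior of $X[-4,-3]$.

\section{Motivation: a characteristic number}

In this section we reduce Theorem \ref{main} to the construction of a suitable family of bundles. One should picture instantons on $Z$, most of them concentrated near a point $x$ that sweeps out the left half of $Z$.

A \emph{spin family} consists of the following data:
\begin{itemize}
\item a closed oriented spin 4-manifold $N$, and $SU(2)$-bundles $E_\pm\to N$;
\item an $SU(2)$-bundle $\E\to N\times Z$ with $c_2=1$ on each slice $\{\mathrm{pt}\}\times Z$;
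\item a map $x$ from an open subset of $N$ to $Z$, which is proper over a connected neighborhood of $V_-$ and has degree $\deg x$ there.
\end{itemize}
With $\Delta$ the Thom class of the diagonal in $Z\times Z$, we require that
\begin{equation}\label{family}
c_2(\E)=\begin{cases}c_2(E_+)&\text{on }N\times P_+,\\ c_2(E_-)+(x\times1)^*\Delta&\text{on }N\times P_-.\end{cases}
\end{equation}
Let $D_\E$ be the family of operators $d_A^*\oplus d_A^+\colon\Omega^1(\E)\to\Omega^0(\E)\oplus\Omega^+(\E)$ on the slices. Define
\[
J=\bigl\langle\ch_2(\ind D_\E+k_-E_-+k_+E_+),[N]\bigr\rangle.
\]

\begin{prop}\label{number}
For any spin family, $J\equiv\frac12\sigma(V)\deg x\pmod 8$.
\end{prop}

\begin{proof}
Put $c_\pm=c_2(E_\pm)[N]$, $b=b_2(P_-)$ and $Q=c_2(\E)^2[N\times Z]$. Evaluating \eqref{family} on $N\times\{z\}$, for $z$ in $P_+$ and then in $P_-$, gives
\[
c_+=c_-+\deg x.
\]
Choose an orthogonal basis $v_i$ of $H_2(P_-;\R)$ with $v_i\cdot v_i=\pm1$. By \eqref{family} and (Z2), the K\"unneth component of $c_2(\E)$ in $H^2(N)\otimes H^2(Z)$ is $\sum_i(v_i\cdot v_i)\,x^*PD(v_i)\otimes PD(v_i)$. Its square is $b\deg x$. Since $Z$ has no odd cohomology,
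\[
Q=2c_++b\deg x.
\]

The index theorem for families \cite{AS} gives
\begin{equation}\label{index}
\ch(\ind D_\E)=-\int_Z\ch(\E)\bigl(2+(1+b^+(Z))[Z]^*\bigr),
\end{equation}
where $[Z]^*$ is the orientation class and $\ch(\E)=2-c_2(\E)+\frac1{12}c_2(\E)^2$. Using $b^+(Z)=k_-+k_+$, we get
\begin{align*}
J&=-\tfrac16Q+(1+k_-+k_+)c_+-k_-c_--k_+c_+\\
&=-\tfrac16Q+c_++k_-\deg x\\
&=\tfrac13Q+\bigl(k_--\tfrac12b\bigr)\deg x\;=\;\tfrac13Q+\tfrac12\sigma(V)\deg x.
\end{align*}

Finally, the Dirac operator on $N\times Z$ coupled to $\E$ has index
\[
\frac{Q}{12}+\frac{\sigma(N)+c_+\sigma(Z)}8+\frac{\sigma(N)\sigma(Z)}{32}.
\]
This is even, because spinors in dimension eight are real and $\E$ is quaternionic. Both signatures are divisible by 16 by Rochlin's theorem. Hence $24\mid Q$.
\end{proof}

It is therefore enough to find a spin family of odd degree with $J=0$. The reason to consider $SU(3)$ is that $D_\E$ governs the deformations of an $SU(2)$ instanton in the directions normal to $SU(2)\subset SU(3)$.

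\section{Background in Yang--Mills theory}

We consider connections on $SU(n)$-bundles with $n=2$ or $3$. Unlabelled norms are $L^2$ norms. The \emph{energy} of $A$ is $\|F_A\|^2/8\pi^2$, and its Chern--Weil form is
\[
\nu_A=\frac1{8\pi^2}\tr(F_A\wedge F_A)=\frac1{8\pi^2}\bigl(|F_A^-|^2-|F_A^+|^2\bigr)\,d\mathrm{vol}.
\]
We use the following standard facts.

\begin{enumerate}
\item[(Y1)] On a geodesic ball, an $L^2_1$ connection of small energy has a Coulomb gauge $d+a$. On any smaller ball, $\|a\|_{L^p_1}\le C(\|F_A\|+\|F_A^+\|_{L^p})$ for $2\le p<\infty$. See \cite{U82} and \cite[\S2.3]{DK}.

\item[(Y2)] Suppose that a sequence of connections has bounded energy, and that $F^+$ is bounded in $L^\infty$. After gauge transformations, a subsequence converges weakly in every $L^p_1$, locally away from finitely many points. At least one unit of energy is lost at each of these points, and the limit extends over them on a possibly different bundle. See \cite{U85}, \cite[\S4.4]{DK} and \cite[\S3]{Kr}.

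\item[(Y3)] An anti-self-dual connection of finite energy on $\R^4$ extends to $S^4$, and its energy is an integer. If the energy is one, it is the standard $SU(2)$ instanton up to translation and dilation, plus a trivial line when $n=3$. For the standard instanton $I$, the operator $d_I^+$ is onto, and its kernel modulo gauge consists of the infinitesimal translations and dilations \cite{AHS}.

\item[(Y4)] If a Fredholm section of a Hilbert bundle has compact zero set, then a small finite rank perturbation cuts out a compact manifold near that set. Its tangent bundle is stably the index bundle. Its cobordism class is invariant under homotopies of sections with compact total zero set. The same holds over a manifold with boundary, extending a given transverse perturbation on the boundary.
\end{enumerate}

The next lemma is the reason that simple connectivity of $\widetilde X$ matters.

\begin{lemma}\label{flat}
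Let $U\subset\operatorname{int}U'$ be compact connected domains such that loops in $U$ contract in $\operatorname{int}U'$. If $\delta=\|F_A\|_{L^2(U')}+\|F_A^+\|_{L^\infty(U')}$ is small enough, then there is a trivialization over $U$ in which $A=d+a$ and
\[
\|a\|_{C^0}+\|a\|_{L^5_1}\le C\delta.
\]
The constants depend only on the domains and the metric.
\end{lemma}

\begin{proof}
Take a finite good cover by small balls of a compact set that contains $U$ and null-homotopies of generators of $\pi_1(U)$. Use the gauges of (Y1) on these balls. The transition functions satisfy $dg_{ij}=g_{ij}a_j-a_ig_{ij}$, so they are within $C\delta$ of constants. The product of these constants along a loop in the nerve changes by at most $C\delta$ when the loop is moved across a triangle. After changing the gauges by constants along a maximal tree, all transition functions over $U$ are therefore within $C\delta$ of the identity. Average the local trivializations with a partition of unity and project to $SU(n)$.
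\end{proof}

\section{Instantons on the long neck}

Let $E\to Z$ be the $SU(n)$-bundle with $c_2=1$. Since $b^+(Z)>0$, the anti-self-duality equation is obstructed at the trivial connection. We weaken the equation on the caps to remove this obstruction.

There are three parameters, chosen in order: $\eps$ small, then $L$ large, then a scale $\lambda_0$ small. In Sections 5.1 and 5.2, constants called $C$ do not depend on any of them.

\subsection{The equation}
Choose closed 2-forms $\eta_j$, each compactly supported in the interior of $P_-$ or $P_+$, whose classes give bases of maximal positive subspaces of $H^2(P_\pm;\R)$. A nonzero combination $\eta$ satisfies $\|\eta^+\|^2-\|\eta^-\|^2=[\eta]^2>0$. So there is $\kappa_0<1$ with
\begin{equation}\label{positive}
\|\eta^-\|\le\kappa_0\|\eta^+\|
\end{equation}
for all such $\eta$. The span $H^+$ of the $\eta_j^+$ is a complement to the image of $d^+$ in $\Omega^+(Z)$. Indeed, it has the right dimension, and $\eta^+=d^+\alpha$ would make $\eta-d\alpha$ anti-self-dual, so that $[\eta]^2\le0$.

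Call a connection $A$ \emph{$\eps$-trivial} if on each cap there is a smooth function $\beta\colon V_\pm\to[0,1]$, and a trivialization near $\supp\beta$ in which $A=d+a$, such that
\[
\|a\|_{L^4(\supp\beta)}+\|d\beta\|_{L^4}+\|1-\beta\|_{L^4}<\eps.
\]
This condition is open and gauge invariant. It permits a concentrated instanton inside a cap, since there are cutoffs vanishing near a point with $\|d\beta\|_{L^4}$ arbitrarily small.

Let $2\gamma$ be the smallest positive Neumann eigenvalue of the Laplacian on the two caps. For $W=E$ or $\ad E$, let $W_\pm(A)$ be the span of the Neumann eigensections of $\nabla_A^*\nabla_A$ on $W|_{V_\pm}$ with eigenvalue less than $\gamma$. When $W=\ad E$ we write $\fg_\pm(A)$.

\begin{lemma}\label{eigen}
If $A$ is $\eps$-trivial, then $\dim W_\pm(A)=\operatorname{rank}W$, and these spaces vary smoothly with $A$, even in the $L^4$ topology. For $s\in W_\pm(A)$ there is a constant section $\bar s$ such that
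\[
\|\nabla_As\|+\|s-\beta\bar s\|\le C\eps\|s\|,\qquad \sup_{P_\pm}|s|\le C\|s\|.
\]
\end{lemma}

\begin{proof}
Kato's inequality and the Sobolev inequality give $\|s\|_{L^4}\le C(\|\nabla_As\|+\|s\|)$ for every connection. Multiplication by $\beta$ carries sections of $W$ to sections of the trivial bundle, and conversely. In either direction it changes $\|s\|$, and increases the norm of the derivative, by at most $C\eps(\|\nabla s\|+\|s\|)$. By the min-max principle, there are exactly $\operatorname{rank}W$ eigenvalues below $C\eps^2$, and the others exceed $\frac32\gamma$.

Smooth dependence follows from this gap, since the quadratic form $\|\nabla_{A+a}s\|^2$ is polynomial in $a\in L^4$. The Poincar\'e inequality for $\beta s$ gives $\bar s$. An eigensection satisfies $d^*d|s|\le\gamma|s|$ weakly, which gives the interior supremum bound.
\end{proof}

Let $\cO_A$ be the space of forms $\sum_j\eta_j^+\otimes\xi_j$, where $\xi_j\in\fg_\pm(A)$ according to the cap containing $\eta_j$. By a \emph{solution} we mean an $\eps$-trivial connection with
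\[
F_A^+\in\cO_A.
\]
This equation is gauge invariant and elliptic modulo gauge. Its index is
\begin{equation}\label{dim}
4n-(n^2-1)(1+b^+(Z))+(n^2-1)b^+(Z)=4n-n^2+1,
\end{equation}
which is 5 for $SU(2)$ and 4 for $SU(3)$.

\begin{lemma}\label{gap}
Let $A$ be a solution, with $F_A^+=\sum\eta_j^+\otimes\xi_j$. On either cap, $q=\|F_A^+\|_{L^2(V_\pm)}$ satisfies
\begin{equation}\label{bounds}
q\le C\eps,\qquad \|\xi_j\|+\sup_{P_\pm}|\xi_j|\le Cq,\qquad\|\nabla_A\xi_j\|\le C\eps q.
\end{equation}
Moreover, there is $\kappa<1$ with the following property. If a connection on $V_\pm'$ has $F^+=\sum\eta_j^+\otimes\xi_j$, satisfies \eqref{bounds}, and has $\|F\|_{L^2(V'_\pm)}\le\sqrt\eps$, then $\|F^+\|\le\kappa\|F^-\|$ on $V_\pm'$.
\end{lemma}

\begin{proof}
The last two bounds in \eqref{bounds} follow from Lemma \ref{eigen} and the linear independence of the $\eta_j^+$. Put $\eta=\sum\eta_j\otimes\bar\xi_j$, so that $\|\beta\eta^+-F_A^+\|\le C\eps q$. Integration by parts gives
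\[
\tfrac12q^2\le\langle F_A^+,\beta\eta^+\rangle=\langle a,d^*(\beta\eta^+)\rangle+\langle a\wedge a,\beta\eta^+\rangle\le C\eps q.
\]

For the second statement, let $\delta=\|F\|_{L^2(V'_\pm)}$. By \eqref{bounds}, $\|F^+\|_{L^\infty}\le C\delta$. So (Z3) and Lemma \ref{flat} give a trivialization on $V_\pm$ with $|a|\le C\delta$. In it, the Poincar\'e inequality shows that $\xi_j$ is within $C\sqrt\eps\,q$ of a constant $\bar\xi_j$ in $L^2$. The form $\eta=\sum\eta_j\otimes\bar\xi_j$ is closed and compactly supported, so
\[
\langle\eta^+,F^+\rangle-\langle\eta^-,F^-\rangle=\int\langle\eta\wedge(da+a\wedge a)\rangle\le Cq\delta^2.
\]
Now use $\|\eta^+-F^+\|\le C\sqrt\eps\,q$, the inequality \eqref{positive}, and $\delta^2\le\sqrt\eps\,(q+\|F^-\|)$. We obtain
\[
(1-C\sqrt\eps)\,q\le(\kappa_0+C\sqrt\eps)\|F^-\|.\qedhere
\]
\end{proof}

In particular, a solution has energy $1+\|F_A^+\|^2/4\pi^2\le1+C\eps^2$.

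\subsection{Compactness}
Fix a smooth function $f\colon Z\to[-1,1]$ equal to $-1$ on $Z_{\le-1}$ and to $1$ on $Z_{\ge1}$. The \emph{mean position} of $A$ is $m(A)=\int f\,\nu_A$.

Fix also a smooth nonincreasing function $\phi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
\[
\Theta_A(x,\lambda)=\int_Z\phi\bigl(\operatorname{dist}(x,y)/\lambda\bigr)\,\nu_A(y).
\]
Here $\lambda\le\lambda_*$, a number less than half the injectivity radius. As in \cite{D83}, the \emph{scale} $\lambda(A)$ is the least $\lambda$ for which $\max_x\Theta_A(x,\lambda)\ge\frac12$. If there is none, the scale is $\lambda_*$.

\begin{prop}\label{apriori}
\leavevmode
\begin{enumerate}
\item If $A$ is a solution with $|m(A)|\le\frac12$, then its energy on $V'_\pm$ is at most $C/L$.
\item Fix $L$, and let $A_i$ be solutions with $\lambda(A_i)\to0$. Then $F_{A_i}^+\to0$ uniformly, and the energy tends to one. After rescaling by $1/\lambda(A_i)$ about a maximum point of $\Theta_{A_i}(\cdot,\lambda(A_i))$, a subsequence converges locally in $L^5_1$ to the standard instanton, modulo gauge.
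\end{enumerate}
\end{prop}

\begin{proof}
(1) The total energy is less than 2. So for some $l$ between $-L+2$ and $-3$, the energy on $X[l-1,l+2]$ is at most $C/L$. Apply Lemma \ref{flat} on $X[l,l+1]$; its constants are independent of $l$ by periodicity. Cutting $A$ off to the trivial connection across this block shows that $\int_{Z_{\le l}}\nu_A$ is within $C/L$ of an integer.

This integer is not negative, since $\|F_A^+\|\le C\eps$. If it were positive, all but $C\eps^2+C/L$ of the energy would lie in $Z_{\le l}$, and we would have $m(A)<-\frac12$. So it is zero, and
\[
\|F_A^-\|^2_{L^2(Z_{\le l})}\le\|F_A^+\|^2_{L^2(V_-)}+C/L.
\]
In particular Lemma \ref{gap} applies on $V_-'$. It gives $(1-\kappa^2)\|F_A^-\|^2_{L^2(Z_{\le l})}\le C/L$, and hence the stated bound. The other cap is symmetric.

(2) Apply (Y2). Energy is lost at some point, because $\lambda(A_i)\to0$. As the total energy is at most $1+C\eps^2$, there is exactly one such point, and the limit $A_\infty$ has energy at most $C\eps^2$. Its bundle therefore has $c_2=0$, so $\|F^+_{A_\infty}\|=\|F^-_{A_\infty}\|$.

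By \eqref{bounds} and Rellich's lemma, a subsequence of the sections $\xi_j$ converges in $L^2$, and \eqref{bounds} holds for $A_\infty$. Lemma \ref{gap}, applied on both caps, gives $\|F^+_{A_\infty}\|\le\kappa\|F^-_{A_\infty}\|$. So $A_\infty$ is flat. Hence $F^+_{A_i}\to0$ in $L^2$, and uniformly by \eqref{bounds}. The energy thus tends to one.

After rescaling, a ball of radius less than one carries at most $\frac12+o(1)$ units of energy. So no energy is lost on compact sets, and the limit is a nonflat anti-self-dual connection on $\R^4$ of energy at most one. Apply (Y3).
\end{proof}

In case (2) the standard instanton accounts for all of the energy. So Lemma \ref{flat} makes $A_i$ nearly trivial in $L^5_1$ outside any fixed ball around the concentration point.

The energy density of the standard instanton is a strictly decreasing function of the distance from its center. Its function $\Theta(\cdot,\lambda)$ thus has a unique maximum, which is nondegenerate, and the maximum value has positive derivative in $\lambda$. By (2) and the implicit function theorem, a solution of small scale has a unique maximum point $x(A)$, its \emph{center}. The pair $(x(A),\lambda(A))$ is the locally unique, nondegenerate solution of
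\begin{equation}\label{center}
\Theta_A(x,\lambda)=\tfrac12,\qquad\nabla_x\Theta_A(x,\lambda)=0,
\end{equation}
and it varies smoothly for connections near $A$. Also $m(A)-f(x(A))\to0$ as $\lambda(A)\to0$.

Take $\lambda_0$ so small that these statements apply whenever $\lambda(A)\le4\lambda_0$. Let $\zeta$ be a smooth nonincreasing function equal to 2 on $(0,\lambda_0/2]$ and to 0 on $[2\lambda_0,\infty)$, with $\zeta(\lambda_0)=1$ and $\zeta'(\lambda_0)<0$. Put
\[
\Psi(A)=m(A)+\zeta(\lambda(A)).
\]
This function is smooth near the set of solutions. Let $\cZ_n$ be the set of gauge equivalence classes of $SU(n)$ solutions with $\Psi=0$. An element of $\cZ_n$ has either $m=0$, or scale between $\lambda_0/2$ and $2\lambda_0$. So one of the two parts of Proposition \ref{apriori} always applies to it.

\begin{prop}\label{compact}
The sets $\cZ_2$ and $\cZ_3$ are compact. Every element of $\cZ_2$ is irreducible. The reducible elements of $\cZ_3$ are exactly the connections $A\oplus\theta$, where $A\in\cZ_2$ and $\theta$ is the trivial connection on a line bundle.
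\end{prop}

\begin{proof}
By Proposition \ref{apriori} and Lemma \ref{flat}, every element of $\cZ_n$ is $\eps/2$-trivial, and so is each of its parallel summands. The scale is at least $\lambda_0/2$, so no energy is lost in (Y2). A sequence thus has a subsequence converging in $C^0$ to an $\eps$-trivial connection, and elliptic regularity makes the convergence smooth. This proves compactness.

Suppose that an element of $\cZ_n$ has a parallel line subbundle $\Lambda$. By Proposition \ref{apriori}, its curvature is as small as we like in $L^1(V_\pm)$. By (Z2), $c_1(\Lambda)$ is detected by finitely many closed forms supported in the caps, so $c_1(\Lambda)=0$. Write $F_\Lambda=i\,d\alpha$.

The Laplacian on $\ad E$ preserves the trivial line spanned by the parallel section that defines $\Lambda$. On that line, its only eigensections with eigenvalue below $\gamma$ are constants. Hence $d^+\alpha\in H^+$, which forces $d\alpha=0$. So $\Lambda$ is trivial with its connection. For $n=2$ this contradicts $c_2=1$. For $n=3$ the complementary summand belongs to $\cZ_2$. The converse is immediate.
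\end{proof}

\subsection{Counting concentrated solutions}
The following is the Taubes--Donaldson gluing theorem at a single point. We include a proof because our equation is not the usual one. Now $\eps$ and $L$ are fixed, and constants are independent of $\lambda$.

\begin{prop}\label{count}
For all small $\lambda$, there is exactly one $SU(2)$ solution with center $x_0$ and scale $\lambda$, up to gauge. It is a transverse zero of the equation together with these five constraints.
\end{prop}

\begin{proof}
Use flat coordinates $y$ centered at $x_0$. Let $B$ be the standard instanton with center $x_0$ and scale $\lambda$, cut off to the trivial connection at a fixed small radius. Away from $x_0$ we use the gauge in which its connection form is $O(\lambda^2/|y|^3)$. Then $\|F_B^+\|\to0$ as $\lambda\to0$.

\smallskip\noindent\emph{Step 1: all such solutions are close to $B$.}
We claim that their $L^4$ distance from $B$, modulo gauge, tends to zero with $\lambda$. For fixed $R$, Proposition \ref{apriori} gives good gauges on $|y|\le R\lambda$ and outside $|y|\le1/R$. The annulus in between is conformally a cylinder $S^3\times[0,T]$, and the $L^4$ norm of a 1-form is conformally invariant.

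Lemma \ref{flat} gives trivializations on overlapping unit blocks of this cylinder with $|a|\le C\delta_l$, where $\delta_l$ is the $L^2$ norm of the curvature on an enlarged block. Consecutive trivializations differ by nearly constant gauge transformations. Starting from the inside, adjust each by a constant and interpolate, ending with the outer region. On the annulus the resulting connection form satisfies
\[
\|a\|_{L^4}^4\le C\sum\delta_l^4\le C\Bigl(\sum\delta_l^2\Bigr)^2.
\]
The right side is small when $R$ is large and $\lambda$ is small. This proves the claim.

\smallskip\noindent\emph{Step 2: the linearization.}
Put
\[
G(A)=\bigl(\Theta_A(x_0,\lambda)-\tfrac12,\ \lambda\nabla_x\Theta_A(x_0,\lambda)\bigr)\in\R^5.
\]
For $a$ small in $L^4$, spectral projection gives an isomorphism $\Pi_a\colon H^+\otimes\su(2)\to\cO_{B+a}$, and $\Pi_0$ is the identity. Define
\[
\cF(a,o)=\bigl(F^+_{B+a}-\Pi_ao,\ G(B+a)\bigr)\in L^2\oplus\R^5
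\]
on pairs with finite norm $\|(a,o)\|_*=\|a\|_{L^4}+\|d_B^+a\|+|o|$. Integration by parts gives $\|d_Ba\|^2\le2\|d_B^+a\|^2+C\|a\|_{L^4}^2$. We also have
\[
8\pi^2(\nu_{B+a}-\nu_B)=d\tr\bigl(2a\wedge F_B+a\wedge d_Ba+\tfrac23a\wedge a\wedge a\bigr),
\]
and the gradients of the test functions in $G$ have $L^4$ norms independent of $\lambda$. Together with Lemma \ref{eigen}, this shows that the first two derivatives of $\cF$ are uniformly bounded on a ball of fixed radius. Also $\cF(0,0)\to0$.

We claim that $D\cF(0,0)$ has a uniformly bounded right inverse, following \cite[\S7.2]{DK}. By (Y3) and the nondegeneracy of \eqref{center}, the operator $(d_I^+,DG)$ on $\R^4$ has a right inverse $T_1\colon L^2\oplus\R^5\to L^4$. Its norm is invariant under scaling. On $Z$, the operator $(a,o)\mapsto d^+a-o$ has a right inverse $T_2$. We take both to have values in $L^2_1$.

Split $\omega=\omega_1+\omega_2$ into its parts inside and outside $|y|=\lambda^{1/2}$. Choose logarithmic cutoffs $\beta_i$ equal to one on these two regions, with $\beta_1=0$ for $|y|\ge\lambda^{1/4}$ and $\beta_2=0$ for $|y|\le\lambda^{3/4}$. Then $\|d\beta_i\|_{L^4}\to0$, and the connection form of $B$ tends to zero in $L^4(\supp\beta_2)$. Since $G$ involves only $|y|\le2\lambda$, the operator
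\[
(\omega,t)\longmapsto\beta_1T_1(\omega_1,t)+\beta_2T_2\omega_2
\]
is a right inverse up to an error of norm $o(1)$. The claim follows. It then holds at every point of sufficiently small norm.

\smallskip\noindent\emph{Step 3: existence and transversality.}
The contraction mapping theorem gives a zero of $\cF$ with $a\in L^2_1$ and norm $o(1)$. By (Y1) and elliptic regularity it is gauge equivalent to a smooth solution. Its curvature is $L^2$-close to that of $B$ and it satisfies $G=0$, so it has center $x_0$ and scale $\lambda$.

Conversely, by Step 1 and Proposition \ref{apriori}, every solution $A$ with this center and scale gives a zero of $\cF$ of norm $o(1)$. So $D\cF$ is onto at $A$. By \eqref{dim} its index modulo gauge is zero. Hence the zero is transverse, and every $(a,o)$ in the kernel of $D\cF$ has $a=d_A\xi$ for some $\xi\in L^4_1$.

\smallskip\noindent\emph{Step 4: uniqueness.}
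Let $A$ and $A'$ be two such solutions. By weak compactness, some $L^4_1$ gauge transformation $g$ minimizes the $L^4$ norm of $a=g^*A'-A$. This norm is $o(1)$. The first variation gives $\int|a|^2\langle a,d_A\xi\rangle=0$ for all $\xi\in L^4_1$. By H\"older's inequality,
\begin{equation}\label{min}
\|a\|_{L^4}\le\|a-d_A\xi\|_{L^4}\quad\text{for all }\xi\in L^4_1.
\end{equation}

Let $v=(a,\dot o)$ be the difference of the two corresponding zeros of $\cF$. Subtracting their equations gives
\[
\|d_B^+a-\dot o\|\le o(1)\bigl(\|a\|_{L^4}+|\dot o|\bigr).
\]
Pair with $\dot o$, which is smooth and supported where $B$ is trivial, and integrate by parts. We find $|\dot o|\le C\|a\|_{L^4}$, and hence $\|v\|_*\le C\|a\|_{L^4}$.

On the other hand, $\|D\cF(v)\|\le C\|v\|_*^2$, where the derivative is taken at $A$. By Steps 2 and 3, there is $\xi$ with $\|a-d_A\xi\|_{L^4}\le C\|v\|_*^2$. Now \eqref{min} gives $\|a\|_{L^4}\le C\|a\|_{L^4}^2$, so $a=0$.
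\end{proof}

\section{Proofs of Theorems 1 and 2}

The set $\cZ_n$ is the zero set of the section
\[
s_n(A)=\bigl(F_A^+\bmod\cO_A,\ \Psi(A)\bigr).
\]
We consider it on a small neighborhood of $\cZ_n$ in the space of $L^2_3$ connections modulo gauge. By \eqref{dim}, $s_2$ has index 4 and $s_3$ has index 3. Let $N$ be the zero set of a small transverse perturbation of $s_2$. By Proposition \ref{compact} and (Y4), it is a closed 4-manifold.

\begin{prop}\label{isfamily}
The manifold $N$ is orientable. With any orientation, it is the base of a spin family of odd degree.
\end{prop}

\begin{proof}
\emph{The bundle $\E$.} The Dirac operator on $Z$ coupled to an $SU(2)$ connection is real. Its index is $-1-\sigma(Z)/4$, which is odd. So the gauge transformation $-1$ acts by $-1$ on its real determinant line. The tensor product of that line with $E$ therefore descends to a universal $SU(2)$-bundle $\E$ over the irreducible connections times $Z$. (This device is from \cite{D86}.) Let $E_\pm$ be the bundles formed by the spaces of small eigensections of $\E$. They are quaternionic line bundles.

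\smallskip\noindent\emph{The map $x$.} Let $x$ be the center, defined on the part of $N$ where $\lambda<3\lambda_0$. No center lies in $Z_{\ge2}$, since there $m$ is close to 1 and $\Psi>0$. If the center lies in $Z_{\le-2}$, then $m$ is close to $-1$, which forces $\lambda_0/2<\lambda<2\lambda_0$. So $x$ is proper over $Z_{\le-2}$.

Its degree mod 2 is the number of zeros of $(s_2,x-x_0)$, counted after perturbation. Replacing $m$ by $(1-t)m-t$, for $0\le t\le1$, keeps this zero set compact. At $t=1$ the conditions become $x=x_0$ and $\lambda=\lambda_0$. By Proposition \ref{count}, the degree is odd.

\smallskip\noindent\emph{The relations \eqref{family}.} Fix a radius $r$ much smaller than the injectivity radius and than the distance from $P_\pm$ to $\partial V_\pm$. Let $A\in\cZ_n$. By Proposition \ref{apriori} and Lemma \ref{flat}, $A$ is as close to trivial in $L^5_1$ as we like on the caps, outside the ball of radius $r/2$ about its center if it has one. Lemma \ref{eigen} and interior elliptic estimates then make the small eigensections uniformly close to constants on the $3r$-neighborhood of $P_\pm$, outside the ball of radius $r$. So evaluation $W_\pm(A)\to W_y$ is an isomorphism at all these points $y$. This remains true for connections near $\cZ_n$.

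It follows that $\E\cong E_+$ over $N\times P_+$. Likewise $\E\cong E_-$ near $N\times P_-$, outside a tube around the graph of $x$. By the Thom isomorphism, $c_2(\E)-c_2(E_-)$ is a multiple of the Thom class of this graph on each of its components. The multiple is the relative second Chern number on the ball about $x(A)$. This equals one, because the connection is nearly trivial on the rest of $Z$. So \eqref{family} holds.

\smallskip\noindent\emph{The spin structure.} For either $n$, the index bundle of $s_n$ at irreducible connections is
\begin{equation}\label{tangent}
\ind D_{\ad}+k_-\fg_-+k_+\fg_+-\R,
\end{equation}
where $D_{\ad}=d_A^*\oplus d_A^+$ acts on $\ad E$. A trivialization of $\Lambda^+$, which exists by (Z1), makes the symbol of $d^*\oplus d^+$ quaternion linear. So $D_{\ad}$ is homotopic to a family of quaternion linear operators, and its index has $w_1=w_2=0$. The same is true of $k_-\fg_-$, since $4\mid k_-$. Finally, evaluation at a point of $P_+$ identifies $\fg_+$ with the universal adjoint bundle there. That bundle is orientable, and for $n=2$ it has $w_2=0$ because it comes from $\E$. Hence $N$ is orientable and spin.
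\end{proof}

\begin{prop}\label{vanish}
For some orientation of $N$, we have $J=0$.
\end{prop}

\begin{proof}
We blow up the $SU(3)$ configuration space along the reducibles. By Proposition \ref{compact}, the only reducibles in $\cZ_3$ are those in $\cZ_2$, and their stabilizer is a circle. The slice theorem describes nearby connections as
\[
A\oplus\theta+\begin{pmatrix}i\alpha&\psi\\-\psi^*&-2i\alpha\end{pmatrix}.
\]
Here $A$ is an irreducible $SU(2)$ connection, $\alpha$ is a small coclosed real 1-form, and $\psi$ is a small element of $\mathcal H_A=\ker d_A^*\subset\Omega^1(\E)$. The circle acts on $\psi$ by complex scalars.

The curvature equation splits according to $\su(3)=\su(2)\oplus\R\oplus\C^2$. By the circle symmetry, its last component vanishes when $\psi=0$. Replace $\psi$ by polar coordinates, and divide that component by the radius. This turns a neighborhood of $\cZ_3$ into a Hilbert manifold $\widehat{\mathcal B}$ with boundary, and $s_3$ into a Fredholm section $\hat s$ of index 3.

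The boundary consists of triples $(A,\alpha,[\psi])$ with $[\psi]\in\mathbb P(\mathcal H_A)$. There the $\R$-component of the equation is $d^+\alpha\in H^+$, which cuts out $\alpha=0$ transversely. The remaining equations are
\[
s_2(A)=0,\qquad\cD_A\psi=0.
\]
The operator $\cD_A$ is complex linear. Up to a term of finite rank, it is $d_A^+$ modulo the forms $\sum\eta_j^+\otimes u_j$ with $u_j\in E_\pm(A)$. Therefore
\[
\ind\cD=\ind D_\E+k_-E_-+k_+E_+.
\]
By \eqref{index}, this virtual bundle has rank zero and rationally trivial $c_1$.

The zero set of $\hat s$ is compact. Indeed, suppose that irreducible elements of $\cZ_3$ converge to $A\oplus\theta$. Then their normalized components $\psi$ satisfy $\cD_A\psi\to0$, and a subsequence converges because $\cD_A$ is Fredholm.

Now perturb $\hat s$ on the boundary. First perturb $s_2$ to obtain $N$. Next choose a trivial bundle $K_2$ of rank $r$ over $N$ that spans the cokernels of $\cD$, and let $K_1=\cD^{-1}(K_2)$. This also has rank $r$, and $\ind\cD=K_1-K_2$. Let $\mathcal L$ be the hyperplane bundle on $\mathbb P(\mathcal H)$, with $h=c_1(\mathcal L)$. On $\mathbb P(K_1)$ the equation $\cD\psi=0$ is a section of $K_2\otimes\mathcal L$. Perturbing it within $K_2$ gives a closed surface $\Sigma\subset\mathbb P(K_1)$ dual to $h^r$. By (Y4), we can extend these perturbations over $\widehat{\mathcal B}$. We obtain a compact 3-manifold $Y\subset\widehat{\mathcal B}$ with $\partial Y=\Sigma$.

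The determinant line of $\hat s$ is orientable, by the discussion of \eqref{tangent} for $n=3$. Use it to orient $Y$. On the boundary, this line is the determinant line of $s_2$ tensored with canonically oriented lines. So we get an orientation of $N$ for which $\Sigma=\partial Y$ is dual to $h^r$ as an oriented surface. The usual formula for the Segre class gives
\[
\langle h,[\Sigma]\rangle=\langle h^{r+1},[\mathbb P(K_1)]\rangle=\langle c_1(K_1)^2-c_2(K_1),[N]\rangle=J.
\]

It remains to extend $h$ over $Y$. The gauge group modulo its center acts freely on the blown-up connections, so there is a universal $PU(3)$-bundle over $\widehat{\mathcal B}\times Z$. It has a rational class $c_3$, defined by normalizing the Chern roots to have sum zero. Over the boundary, this bundle is the projectivization of $(\E\otimes\mathcal L^{\pm1})\oplus\C$. There
\[
c_3=\mp\tfrac23h\bigl(c_2(\E)+\tfrac19h^2\bigr),\qquad\text{so}\qquad c_3/[Z]=\mp\tfrac23h.
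\]
The class $c_3/[Z]$ is defined on all of $\widehat{\mathcal B}$. Hence $\langle h,[\partial Y]\rangle=0$, and $J=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{isfamily} and \ref{vanish} give a spin family of odd degree with $J=0$. By Proposition \ref{number}, $\sigma(V)\deg x\equiv0\pmod{16}$. So $\mu(X)=0$. The statement about 2-knots follows from Section 2.1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scob}]
Choose a homeomorphism $X\to S^1\times S^3$. Give the boundary of the topological manifold $W=X\times[0,1]$ the smooth structure of $X$ at one end and the standard structure at the other. The only obstruction to extending these over $W$ is the Kirby--Siebenmann class in $H^4(W,\partial W;\Z/2)\cong\Z/2$; see \cite{KS} and \cite[\S8.3]{FQ}.

Let $U\subset\widetilde X$ be the region between a lift of $M$ and a disjoint lift of the standard 3-sphere. Embed $U$ as a bicollared hypersurface in $\widetilde X\times[0,1]$, with these two boundary components at the two ends. It represents the generator of $H_4(W,\partial W;\Z/2)$, so the obstruction is the Kirby--Siebenmann invariant of $U$. For a spin manifold this is $(\sigma(U)-\mu(\partial U))/8$ mod 2 \cite[\S10.2]{FQ}. We have $\sigma(U)=0$ because $U\subset\widetilde X$, and $\mu(\partial U)=0$ by Theorem \ref{main}. So $W$ can be smoothed. It is an $h$-cobordism, and it is an $s$-cobordism because the Whitehead group of $\Z$ is trivial.
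\end{proof}

\begin{remark}
Theorem \ref{scob} does not say that $X$ is diffeomorphic to $S^1\times S^3$. Nor have we proved the Furuta--Ohta conjecture for other fundamental groups. In general the neck carries nontrivial flat connections, so Lemma \ref{flat} does not apply, and the moduli spaces acquire further ends.
\end{remark}

\end{document}
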